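\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ques}[theo]{Question}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hO}{\widehat{\Omega}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}

\title{Local uniformisation with arbitrarily small different}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the valuation ring of any real valuation on a function field of characteristic $p$ becomes a filtered colimit of smooth algebras after a separable extension whose different is as small as one likes. The same method shows that the analytic cohomology of $\OO^+$ on a smooth proper rigid space is almost finitely generated, in equal and in mixed characteristic.
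\end{abstract}

Zariski proved local uniformisation in characteristic zero in \cite{Zar40}. In characteristic $p$ even the following consequence of it, which is the form used in $K$-theory, is open.

\begin{ques} \label{ques}
Let $V$ be a valuation ring containing a perfect field $k$ of characteristic $p$. Is $V$ a filtered colimit of smooth $k$-algebras?
\end{ques}

Local uniformisation is known in dimension at most three \cite{CP09} and for Abhyankar valuations \cite{KK05}, and it reduces to valuations of rank one \cite{NS14}. In general it is known after a finite extension of the function field, and there is a long line of work on how mild this extension can be. It can be taken separable \cite{dJ96}, \cite{KK09}, of $p$-power degree \cite{Tem17}, or purely inseparable \cite[Thm.1.3.2]{Tem13}. To our knowledge, none of these results bounds its wild ramification.

In this note we show that the wild ramification can be made arbitrarily small. For a finite separable extension $L/K$ of real valued fields put
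\[ \delta(L/K) = \inf \{ v(\Tr_{\widehat L/\widehat K} x) : x \in \OO_{\widehat L} \}. \]
This vanishes for tame extensions, and if $v$ is not discrete it is the valuation of the different. For a separable algebraic extension, $\delta$ is the supremum over the finite subextensions.

\begin{theo} \label{theo:lu}
Let $k$ be a perfect field of characteristic $p$, let $K \supseteq k$ be a field with a valuation $v: K^\times \to \RR$ which is trivial on $k$, and let $\eps > 0$.
\begin{enumerate}
\item If $[K:K^p] < \infty$, for example if $K$ is a function field over $k$, then there is a separable algebraic extension of valued fields $L/K$ with $\delta(L/K) < \eps$ such that $\OO_L$ is a filtered colimit of smooth $k$-algebras.
\item In general, for every finitely generated $k$-algebra $A \subseteq \OO_K$ there is a finite separable extension of valued fields $L/K$ with $\delta(L/K) < \eps$ such that $A \to \OO_L$ factors through a smooth $k$-algebra.
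\end{enumerate}
\end{theo}

Coherent cohomology almost descends along an extension with small different, by the trace. This leads to a finiteness theorem for Riemann--Zariski spaces. Recall that a qcqs rigid space, seen as an adic space with the sheaf $\OO^+$, is the limit of its formal models.

\begin{theo} \label{theo:fin}
Let $C$ be a complete algebraically closed nonarchimedean field of residue characteristic $p > 0$, and let $X$ be a smooth qcqs rigid space over $C$. For every $c \in \m_C$ there is a formal model $\fX$ of $X$ such that $c$ kills the cokernel of
\[ H^i(\fX, \OO_\fX) \to H^i(X, \OO^+) \]
for all $i$. In particular, if $X$ is proper then each $H^i(X, \OO^+)$ is an almost finitely generated $\OO_C$-module.
\end{theo}

Cohomology here is for the analytic topology. Bartenwerfer proved that the higher cohomology of $\OO^+$ on a smooth affinoid is killed by \emph{some} nonzero constant \cite{Bar}, \cite[Thm.17]{KST20}. For proper $X$ this gives finite generation up to bounded torsion, which Merici--R\"ulling--Saito recently used to construct lattices in coherent cohomology \cite[Thm.1]{MRS26}. Theorem~\ref{theo:fin} controls the torsion as well.

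\begin{rema}
We do not answer Question~\ref{ques}, which asks for $L = K$. As in that question, the smooth algebras in Theorem~\ref{theo:lu} may have dimension larger than the transcendence degree of $K$. In Theorem~\ref{theo:fin} the model depends on $c$, and we do not prove finite generation on the nose.
\end{rema}

\emph{Some $K$-theory.} Kelly's counter-examples \cite{Kel26} show that the Krull dimension of a non-noetherian ring does not bound its negative $K$-theory. The correct bound is the dimension of the Riemann--Zariski space. This is one instance of a general method, which studies the $K$-theory of singular schemes through valuation rings \cite{KM21} and the cohomology of towers of blowups \cite{CHSW08}, \cite{KST18}. The towers in \cite{Kel26} are regular by construction. In general, regularity of the local rings is Question~\ref{ques}, and finiteness of the cohomology is usually obtained from resolution of singularities. Our theorems are unconditional approximations to these two inputs. We make no new claim about $K$-groups themselves.

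\emph{Sketch of the construction.} Suppose $K$ is complete. By Temkin's theorem, the tower $K \subseteq K^{1/p} \subseteq K^{1/p^2} \subseteq \dots$ uniformises $K$, but its traces are zero. We keep the fields and move the embeddings. Choose a $p$-basis $u$ of $K$ whose monomials are almost orthogonal. Then the Taylor series in $u$ of every element of $K$ converges on a polydisc of radius almost one. So we can translate the inclusion $K \subseteq K^{1/p}$ to an embedding $\theta$ with
\[ \theta(u) = w^p + \mu w, \qquad w = u^{1/p}, \]
where $v(\mu)$ is positive and tiny. Since $v(\mu)$ is tiny, $\theta$ has small different. Since $v(\mu)$ is positive, $\theta^n$ is joined to the inclusion $K \subseteq K^{1/p^n}$ by a polydisc which does not depend on $n$. A polydisc over a smooth algebra is smooth, so the new tower uniformises $K$ too.

\emph{Credit.} Theorem~\ref{theo:lu} depends on \cite{Tem13}. Deforming a $p$-th root to an Artin--Schreier root is an old device, see for example \cite{Kuh10}. What we add is an estimate on the radius of convergence which makes the deformation almost \'etale. Lemma~\ref{lemm:neron} is a form of N\'eron desingularisation. In Lemma~\ref{lemm:chart}, the finite \'etale charts are due to Kedlaya and Achinger \cite{Ked05}, \cite{Ach17}, and the use of traces to a polydisc follows the proof of Bartenwerfer's theorem. This note was written by an AI system.

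\emph{Conventions.} On $K\langle Z \rangle$ we use the Gauss valuation, and the valuation of a tuple is the minimum of those of its entries. For finite separable extensions $M/L/K$ of complete fields with dense value groups, scaling by elements of $K$ gives
\begin{gather}
\delta(L/K) = \sup \{ -v(x) : \Tr(x\OO_L) \subseteq \OO_K \} < \infty, \label{equa:dual} \\
\delta(L/K) \leq \delta(M/K) \leq \delta(M/L) + \delta(L/K). \label{equa:tower}
\end{gather}

\section{A construction in characteristic $p$} \label{sec:charp}

\begin{prop} \label{prop:charp}
Let $K$ be a complete real valued field of characteristic $p$ with dense value group and $[K:K^p] = p^e$. Put $K_n = K^{1/p^n}$ and let $\eps > 0$. There are a ring homomorphism $\sigma: K \to K\langle Z_1, \dots, Z_e \rangle$ and an isometric endomorphism $\theta$ of $\bigcup K_n$, with $\theta(K_n) \subseteq K_{n+1}$, such that:
\begin{enumerate}
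\item $v(\sigma f - f) > v(f)$ for all $f \neq 0$, and $\sigma$ fixes every perfect subfield of $K$;
\item for each $n$ there is $\zeta_n \in \m_{K_n}^e$ with $\theta^n(f) = \sigma(f)(\zeta_n)$ for all $f \in K$;
\item $K_n$ is a finite separable extension of $\theta^n(K)$, and $\delta(K_n/\theta^n K) < \eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\eta > 0$ with $2(5e+1)\eta < \eps$. By Lemma~\ref{lemm:basis} below there is a $p$-basis $u_1, \dots, u_e \in \m_K$ such that
\begin{equation} \label{equa:orth}
f = \sum_{\alpha \in [0,p)^e} f_\alpha^p u^\alpha \qquad \Longrightarrow \qquad v(f_\alpha^p) \geq v(f) - \eta.
\end{equation}

\emph{The Taylor map $\sigma$.} Let $q$ be a power of $p$. Iterating \eqref{equa:orth}, every $f \in K$ is uniquely a sum $\sum_{\beta \in [0,q)^e} f_\beta^q u^\beta$, and
\[ v(f_\beta^q) \geq v(f) - \eta(1 + p + \dots + q/p) = v(f) - \eta \tfrac{q-1}{p-1}. \]
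There is a unique $K^q$-algebra map $K \to K[T]/(T_1^q, \dots, T_e^q)$ with $u_i \mapsto u_i + T_i$. These maps are compatible as $q$ grows, so they define a ring homomorphism $f \mapsto \sum \partial_\alpha(f) T^\alpha$ from $K$ to $K[[T]]$, with $\partial_0 f = f$. For $\alpha \neq 0$ let $q$ be the least power of $p$ exceeding every $\alpha_i$. Then $q \leq p|\alpha|$ and $\partial_\alpha f = \sum_\beta \binom{\beta}{\alpha} f_\beta^q u^{\beta - \alpha}$, so
\[ v(\partial_\alpha f) \geq v(f) - 2\eta|\alpha|. \]
Choose $\mu \in K$ with $4\eta \leq v(\mu) \leq 5\eta$ and set $\sigma(f) = \sum \partial_\alpha(f) \mu^{|\alpha|} Z^\alpha$. This lies in $K\langle Z \rangle$, and
\begin{equation} \label{equa:close}
v(\sigma f - f) \geq v(f) + 2\eta, \qquad \sigma(u_i) = u_i + \mu Z_i.
\end{equation}
A perfect subfield is contained in every $K^q$, so $\sigma$ fixes it. This proves (1).

\emph{The endomorphism $\theta$.} Put $w_i = u_i^{1/p}$ and define $\theta: K \to K_1$ by $\theta(f) = \sigma(f)(w)$. It is isometric by \eqref{equa:close}. Extend it to $\bigcup K_n$ by $\theta(f^{1/q}) = \theta(f)^{1/q}$. For $f \in K$ we have $\theta^n f - f = \sum_{j<n} \theta^j(\theta f - f)$. Hence $v(\theta^n f - f) \geq v(f) + 2\eta$, and
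\[ \zeta_n := \mu^{-1}(\theta^n u - u) = \mu^{-1} \sum_{j<n} \theta^j(\mu w) \in \m_{K_n}^e. \]
The homomorphisms $\phi = \theta^n$ and $\phi' = \sigma(-)(\zeta_n)$ from $K$ to $K_n$ agree on $u$. Let $\gamma$ be the infimum of $v(\phi f - \phi' f) - v(f)$ over $f \in K^\times$, so $\gamma \geq 2\eta$. With the notation of \eqref{equa:orth},
\[ \phi f - \phi' f = \sum (\phi f_\alpha - \phi' f_\alpha)^p \, \phi(u)^\alpha, \]
which gives $\gamma \geq p\gamma - \eta$. A finite $\gamma \geq 2\eta$ cannot satisfy this. So $\phi = \phi'$, which is (2).

\emph{The extension $K_1/\theta K$ is finite and separable.} Write $E = \theta(K)$. Taking $p$-th roots in \eqref{equa:orth}, every $f \in K_1$ is $\sum f_\alpha w^\alpha$ with $f_\alpha \in K$ and $v(f_\alpha) \geq v(f) - \eta/p$. By \eqref{equa:close}, the difference $f - \sum \theta(f_\alpha) w^\alpha$ has valuation at least $v(f) + \eta$. Repeating this and using that $E$ is complete, we see that the $w^\alpha$ span $K_1$ over $E$.

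Choose $\varpi \in K$ with
\[ \eta/p + e(p-1)v(\mu) \leq v(\varpi) \leq \eta + 5e(p-1)\eta. \]
For $f \in \OO_{K_1}$ we have $\varpi f = \sum (\varpi f_\alpha \mu^{-|\alpha|})(\mu w)^\alpha$. The first factors lie in $\OO_K = \OO_{K_1}^p$, and $\mu w_i = \theta(u_i) - u_i$. Therefore
\begin{equation} \label{equa:frob}
\varpi \OO_{K_1} \subseteq \OO_{K_1}^p \cdot \OO_E,
\end{equation}
where the right side is the subring generated by $\OO_{K_1}^p$ and $\OO_E$. In particular $K_1 = K_1^p E$, so $K_1/E$ is separable.

\emph{The different is small.} Let $D = \{x \in K_1 : \Tr_{K_1/E}(x\OO_{K_1}) \subseteq \OO_E\}$. Since $\Tr(y^p) = \Tr(y)^p$, \eqref{equa:frob} shows that $x \in D$ implies $\varpi x^p \in D$. By \eqref{equa:dual}, the number $\delta = \delta(K_1/E)$ therefore satisfies $p\delta - v(\varpi) \leq \delta$. So $\delta \leq (5e+1)\eta$. Taking roots, $\delta(K_{j+1}/\theta K_j) = \delta/p^j$. By \eqref{equa:tower} we get $\delta(K_n/\theta^n K) \leq 2\delta < \eps$.
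\end{proof}

\begin{lemm} \label{lemm:basis}
For $K$ as in Proposition~\ref{prop:charp} and any $\eta > 0$, there is a $p$-basis $u_1, \dots, u_e \in \m_K$ satisfying \eqref{equa:orth}.
\end{lemm}

\begin{proof}
We may assume $e \geq 1$. Put $\gamma = \eta/(e(p-1))$ and choose a chain of extensions of degree $p$ from $K^p$ to $K$. All the fields in it are complete with dense value group. It suffices to find, for each step $E \subseteq E'$, a generator $a \in \m_{E'}$ such that
\begin{equation} \label{equa:gauss}
v(g(a)) \leq v(g) + (p-1)\gamma \qquad \text{for all } g \in E[X] \text{ of degree} < p.
\end{equation}
Take any $a \in E' \setminus E$. Since $E$ is closed, $\sup_{b \in E} v(a-b)$ is finite. After translating and scaling $a$ by elements of $E$, we have $v(a) > 0$ and $v(a-b) \leq \gamma$ for all $b \in E$.

Let $r$ be algebraic of degree $< p$ over $E$. Automorphisms of $\overline{E}/E$ preserve $v$ and fix $a$, so $v(a-r') = v(a-r)$ for every conjugate $r'$ of $r$. The mean $b$ of these conjugates lies in $E$, and so $v(a-r) \leq v(a-b) \leq \gamma$. If $v(r) < 0$ then $v(a-r) = v(r)$. In both cases $v(a-r) \leq \min(0, v(r)) + \gamma$. Factoring $g$ over $\overline{E}$ gives \eqref{equa:gauss}.
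\end{proof}

\section{Uniformising the tower} \label{sec:lu}

We use two standard facts. First, a $k$-algebra is a filtered colimit of smooth $k$-algebras if and only if every map to it from a finitely presented $k$-algebra factors through a smooth one \cite[07C3]{Sta}. Second, a perfect valuation ring containing $k$ is such a colimit. This is Temkin's theorem \cite[Thm.1.3.2]{Tem13}; see also \cite[Prop.4.1.1]{AD21}.

Let $A = k[x_1, \dots, x_m]/I$ be a domain. It is generically smooth. So after reordering the variables there are $f_1, \dots, f_l \in I$ and $g \in k[x]$ with
\begin{equation} \label{equa:h}
gI \subseteq (f_1, \dots, f_l), \qquad h := g\Delta \notin I, \qquad \text{where } \Delta = \det(\partial f_i/\partial x_j)_{i,j \leq l}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo:lu}]
If $v$ is trivial or discrete then $\OO_K$ is regular, and we can take $L = K$ by Popescu's theorem \cite[07GC]{Sta}. So assume that the value group is dense.

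\emph{The field $L$.} Suppose $[K:K^p] < \infty$. Then $\widehat K = \widehat K^p K$, so we can apply Proposition~\ref{prop:charp} to $K_0 = \widehat K$ and $\eps/2$. Regard
\[ K_0 \xrightarrow{\theta} K_1 \xrightarrow{\theta} K_2 \xrightarrow{\theta} \dots \]
as a tower of finite separable extensions. These maps are $k$-linear. Let $L_n$ be the separable closure of $K$ in $K_n$. It is henselian, and it is dense in $K_n$ by Krasner's lemma. Put $L = \varinjlim L_n$. The completion of a finite subextension of $L/K$ lies in some $K_n$, so $\delta(L/K) \leq \eps/2$.

\emph{Approximate solutions.} Let $A \subseteq \OO_{K_j}$ be a finitely generated $k$-algebra, presented as in \eqref{equa:h}, and let $\xi \in \OO_{K_j}^m$ be the image of $x$. We claim that there are $n \geq 0$, a smooth $k$-algebra $S$, a map $\rho: S \to \OO_{K_{j+n}}$ and $y \in S^m$ with
\begin{equation} \label{equa:approx}
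f_i(y) \in h(y)^2 S \quad \text{for all } i, \qquad v(\theta^n \xi - \rho y) > 2v(h(\xi)).
\end{equation}
The $p^j$-th power map identifies the tower starting at $K_j$ with the tower starting at $K_0$. It scales valuations and acts on $k$ by an automorphism. So we may assume $j = 0$.

Truncate $\sigma(\xi)$ to get $y \in \OO_{K_0}[Z]^m$ with $v(y - \sigma\xi) > 2v(h(\xi))$. Since $f_i(\sigma\xi) = \sigma(f_i(\xi)) = 0$, the polynomials $f_i(y)$ are divisible by $h(\xi)^2$. By Proposition~\ref{prop:charp}(1) we have $h(y) = h(\xi)(1+r)$ with $r \in \m_{K_0}[Z]$. Hence $f_i(y) \in h(y)^2 R$, where
\[ R = \bigcup_n R_n, \qquad R_n = \OO_{K_n}[Z, (1+r)^{-1}], \]
and the union is along the \emph{inclusions} $K_n \subseteq K_{n+1}$. By Temkin's theorem $R$ is a filtered colimit of smooth $k$-algebras. So $y$ and the divisibilities $f_i(y) \in h(y)^2R$ descend to a smooth $k$-algebra $S \to R$. The image of $S$ lies in some $R_n$. Let $\rho: S \to R_n \to \OO_{K_n}$ be evaluation at $Z = \zeta_n$. Since $\theta^n \xi = \sigma(\xi)(\zeta_n)$, we obtain \eqref{equa:approx}.

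\emph{The ring $\OO_L$ is a filtered colimit of smooth algebras.} Any finitely generated $k$-subalgebra $A$ of $\OO_L$ lies in some $\OO_{L_j}$. Take $n, S, \rho, y$ as in \eqref{equa:approx}. Since $S$ is smooth and $L_{j+n}$ is henselian and dense in $K_{j+n}$, we can approximate $\rho$ arbitrarily well by maps $S \to \OO_{L_{j+n}}$. So we may assume that $\rho$ lands in $\OO_{L_{j+n}}$. By Lemma~\ref{lemm:neron} below, $A \to \OO_{L_{j+n}}$ factors through a smooth $k$-algebra. This proves (1).

\emph{Arbitrary $K$.} Let $F = \Frac A$. If $v$ is trivial or discrete on $F$, then Popescu's theorem for $\OO_F$ lets us take $L = K$. Otherwise (1) gives a finite separable $F'/F$ such that $A \to \OO_{F'}$ factors through a smooth algebra, together with $b \in \OO_{\widehat{F'}}$ such that $v(\Tr b) < \eps$. Write $\widehat K \otimes_{\widehat F} \widehat{F'} = \prod M_i$ as a product of fields. Then $\Tr b = \sum \Tr_{M_i/\widehat K} b$, so $\delta(M_i/\widehat K) < \eps$ for some $i$. Take for $L$ the dense subfield $KF'$ of $M_i$.
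\end{proof}

\begin{lemm} \label{lemm:neron}
Let $A$ be as in \eqref{equa:h}, let $A \to W$ be an injection into a real valuation ring, and let $\xi \in W^m$ be the image of $x$. Suppose there are a smooth $k$-algebra $S$, a $k$-algebra map $\rho: S \to W$ and $y \in S^m$ with $f_i(y) \in h(y)^2S$ for all $i$ and $v(\xi - \rho y) > 2v(h(\xi))$. Then $A \to W$ factors through a smooth $k$-algebra.
\end{lemm}

\begin{proof}
Let $J$ be the Jacobian matrix of $(f_1, \dots, f_l, x_{l+1}, \dots, x_m)$ at $y$ and let $G$ be its adjugate, so that $JG = GJ = \Delta(y)$. Introduce variables $s_1, \dots, s_m$ and put $X = y + h(y)Gs$. Write $f_i(y) = h(y)\Delta(y)a_i$. Taylor expansion gives
\[ f_i(X) = h(y)\Delta(y) P_i, \qquad P_i = a_i + s_i + g(y)Q_i, \]
with $Q_i \in (s)^2 S[s]$. Put $D = \det(\partial P_i/\partial s_j)_{i,j \leq l} \in 1 + (s)$. The algebra $S' = S[s, D^{-1}]/(P_1, \dots, P_l)$ is smooth over $S$.

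We have $v(\rho h(y)) = v(h(\xi)) < \infty$. Extend $\rho$ to $S[s]$ by
\[ s \mapsto \frac{\rho(J)(\xi - \rho y)}{\rho(h(y)\Delta(y))} \in \m_W^m. \]
Then $X \mapsto \xi$, so $P_i \mapsto 0$, and $D$ maps to a unit. We get a map $S' \to W$. The smooth algebra $S'$ is a finite product of domains, and we replace it by the factor which maps to $W$. In $S'$ we have $f_i(X) = 0$ for all $i$, and $g(X) \neq 0$ because $g(\xi) \neq 0$. So $I$ vanishes at $X$, and $x \mapsto X$ defines the required map $A \to S'$.
\end{proof}

\section{A construction in mixed characteristic} \label{sec:mixed}

This section is only needed for Theorem~\ref{theo:fin} when $C$ has characteristic zero. We replace Lemma~\ref{lemm:basis} by two results of Gabber and Ramero.
\begin{enumerate}
\item[(GR1)] For a valued extension $K$ of an algebraically closed valued field $C$, the cotangent complex $\LL_{\OO_K/\OO_C}$ is a torsion-free module in degree zero \cite[Thms.6.5.8, 6.5.20]{GR03}.
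\item[(GR2)] For a finite separable extension $L/K$ of complete non-discrete rank one fields, $\LL_{\OO_L/\OO_K} = \Omega_{\OO_L/\OO_K}$, and the zeroth Fitting ideal of this almost module is the different \cite[Thm.6.3.23]{GR03}.
\end{enumerate}

\begin{prop} \label{prop:mixed}
Let $C$ be a complete algebraically closed extension of $\mathbb{Q}_p$. Let $K/C$ be a complete extension which has a dense subfield of finite transcendence degree over $C$, and let $\eps > 0$. There is a $C$-algebra map $\sigma: K \to K\langle Z_1, \dots, Z_e \rangle$, with $v(\sigma f - f) > v(f)$ for $f \neq 0$, which has the following property. For every finite extension $L/K$ there is $\zeta \in \m_L^e$ such that $\theta = \sigma(-)(\zeta)$ makes $L$ a finite extension of $\theta(K)$ with $\delta(L/\theta K) < \eps$.
\end{prop}

\begin{proof}
For $t \in v(C^\times)$ let $\pi^t$ denote an element of $C$ of valuation $t$. Let $\hO_K$ be the $p$-adic completion of $\Omega_{\OO_K/\OO_C}$, and let $K'$ be the dense subfield. Then $\hO_K$ is also the completion of $N = \Omega_{\OO_{K'}/\OO_C} \otimes \OO_K$, which is torsion-free of finite rank by (GR1). Since $K$ is complete, $N/\bigcap p^nN$ is a bounded open submodule of a finite dimensional $K$-vector space, and so it equals $\hO_K$. Let $e$ be its rank.

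Fix a positive $\eta \in v(C^\times)$ with $e(5e+1)\eta < \eps$, and put $\varpi = \pi^\eta$ and $\mu = \varpi^3$. Choose $u_1, \dots, u_e \in \OO_K$ such that the valuation of $du_1 \wedge \dots \wedge du_e$ is within $\eta$ of the infimum over all such tuples. By Cramer's rule,
\begin{equation} \label{equa:cramer}
\varpi \hO_K \subseteq \textstyle\bigoplus \OO_K \, du_i.
\end{equation}

\emph{The Taylor map $\sigma$.} Make $\OO_K$ an $\OO_C[U]$-algebra by $U \mapsto u$, and put $\LL = \LL_{\OO_K/\OO_C[U]}$. By (GR1) its derived completion is $\hO_K/\bigoplus \OO_K du_i$. So $\varpi$ kills $\Ext^1(\LL, M)$ whenever $M$ is killed by a power of $p$.

Make $R = \OO_K\langle Z \rangle$ an $\OO_C[U]$-algebra by $U \mapsto u + \mu Z$. The inclusion gives an $\OO_C[U]$-algebra map $\OO_K \to R/\pi^{3\eta}$. Suppose we have such a map to $R/\pi^t$ with $t > 2\eta$. Consider the morphism of square-zero extensions
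\[ (R/\pi^{2t-\eta} \to R/\pi^t) \longrightarrow (R/\pi^{2t-2\eta} \to R/\pi^{t-\eta}). \]
On kernels it is $\varpi$ times an isomorphism. So the obstruction to lifting along the second extension is $\varpi$ times a class in $\Ext^1(\LL, -)$, and it vanishes. Thus we get a map to $R/\pi^{2t-2\eta}$ which agrees with the given one modulo $\pi^{t-\eta}$. Starting from $t = 3\eta$, these maps converge to an $\OO_C[U]$-algebra map $\sigma: \OO_K \to R$ which is the inclusion modulo $\pi^{2\eta}$. Invert $p$. Since $v(C^\times)$ is dense, \eqref{equa:close} holds for this $\sigma$ too.

\emph{The extension $L/\theta K$ is finite.} Let $\zeta \in \m_L^e$ be arbitrary. A finite dimensional normed space over a complete field has almost orthogonal bases. So $L$ has a $K$-basis $b_j$ such that $f = \sum f_j b_j$ implies $v(f_jb_j) \geq v(f) - \eta$. Then $v(f - \sum \theta(f_j)b_j) \geq v(f) + \eta$, and by successive approximation the $b_j$ span $L$ over $\theta(K)$.

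\emph{The different is small for a suitable $\zeta$.} The module $\Omega_{\OO_L/\OO_K}$ is killed by a power of $p$, so (GR2) shows that $\hO_L$ also has rank $e$. Choose $z_1, \dots, z_e \in \OO_L$ satisfying \eqref{equa:cramer} for $L$. Write $du = M\,dz$, so that the matrix $\varpi M$ is integral. Take $\zeta = \lambda \varpi z$ with $\lambda \in \OO_C$. Then
\[ \varpi \, d\theta(u) = (\varpi M + \mu\varpi^2\lambda)\,dz. \]
The determinant $D$ of this matrix is a polynomial in $\lambda$ over $\OO_L$ whose leading coefficient has valuation $5e\eta$. The residue field of $C$ is infinite, so we can choose $\lambda$ with $v(D) \leq 5e\eta$. Then $\varpi D$ kills $\hO_L/\sum \OO_L \, d\theta(u_i)$.

The module $\Omega_{\OO_L/\theta\OO_K}$ is killed by a power of $p$, so it is a quotient of $\hO_L/\sum \OO_L \, d\theta(u_i)$. Hence it is killed by $\varpi D$, and its finitely generated submodules need at most $e$ generators. So its Fitting ideal almost contains $(\varpi D)^e$. By (GR2), $\delta(L/\theta K) \leq e(5e+1)\eta$.
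\end{proof}

\section{The cohomology of $\OO^+$} \label{sec:fin}

Let $C$ be as in Theorem~\ref{theo:fin}, fix a nonzero $\pi \in \m_C$, and write $\BB^n$ for the closed unit polydisc. Two morphisms of reduced affinoids are \emph{congruent modulo $\pi^N$} if they induce the same map on $\OO^+/\pi^N$. We use the following standard facts.
\begin{enumerate}
\item[(R1)] For $i > 0$, the group $H^i(\BB^n, \OO^+)$ is killed by $\m_C$. This follows from the theorem of Bartenwerfer and van der Put that the sheaf of functions of norm $< 1$ is acyclic on $\BB^n$ \cite{vdP82}, \cite[Thm.13]{KST20}.
\item[(R2)] If $g$ is finite \'etale then $R^ig_*\OO^+ = 0$ for $i > 0$. Indeed, by flattening \cite{BL93}, finite morphisms are cofinal among the formal models of $g$.
\item[(R3)] Let $Y$ be a smooth affinoid, and let $R$ be the $\pi$-adic completion of a filtered colimit of rings $\OO^+(W_j)$ of reduced affinoids. Every $\OO_C$-algebra map $\OO^+(Y) \to R$ agrees modulo any given $\pi^N$ with one induced by a morphism $W_j \to Y$. This is Elkik's approximation lemma \cite[Lem.1]{Elk73}, \cite[\S5.4]{GR03}.
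\item[(R4)] Let $X$ be an affinoid which is \'etale over $\BB^d$. There are $a: X \times \BB^d \to X$ and $N$ such that, whenever $f, f': W \to X$ are congruent modulo $\pi^N$, we have $f' = a \circ (f, y)$ for some $y: W \to \BB^d$. This is the implicit function theorem along the diagonal of $X \times X$.
\end{enumerate}

\begin{prop} \label{prop:local}
Let $X$ be a smooth affinoid over $C$ and let $c \in \m_C$. Every point $z$ of the adic space $X$ has an affinoid neighbourhood $U$ such that $c$ kills the map $H^i(X, \OO^+) \to H^i(U, \OO^+)$ for all $i > 0$.
\end{prop}

\begin{proof}
We may assume $c \neq 0$, and since $c$ has a square root it is enough to show that $c^2$ kills the map. Shrinking $X$, we may assume it is \'etale over $\BB^d$. Fix $a$ and $N$ as in (R4).

Let $(K, K^+)$ be the completed residue field of $z$, so $\m_K \subseteq K^+ \subseteq \OO_K$, and $K^+$ is the completed colimit of the $\OO^+(U)$ for $U \ni z$. The field $K$ has a dense subfield of finite transcendence degree over $C$. In particular $[K:K^p] < \infty$ in characteristic $p$. Take $\sigma$ from Proposition~\ref{prop:charp} or Proposition~\ref{prop:mixed}, with $\eps = v(c)$.

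\emph{Spreading out $\sigma$.} Since $v(\sigma f - f) > v(f)$, we have $\sigma(K^+) \subseteq K^+\langle Z \rangle$. By (R3) there are an affinoid neighbourhood $Y$ of $z$ and a morphism
\[ s: Y \times \BB^e \to X \]
whose restriction to $z$ agrees modulo $\pi^N$ with $\OO^+(X) \to K^+ \xrightarrow{\sigma} K^+\langle Z \rangle$. By Lemma~\ref{lemm:chart} below there are a finite \'etale map $x: Y \to \BB^d$ and a power $q$ of $p$ such that $c$ kills $H^i(Y_q \times \BB^{e+d}, \OO^+)$ for all $i > 0$. Here $Y_q \to Y$ adjoins $q$-th roots of the $x_j$.

\emph{A cover with small different.} Choose a finite extension $L/K$ containing $q$-th roots of the $x_j(z)$; in characteristic $p$ take $L = K^{1/q}$. By the choice of $\sigma$, there is $\zeta \in \m_L^e$ such that $\theta = \sigma(-)(\zeta)$ makes $L$ a finite separable extension of $\theta(K)$ with $\delta(L/\theta K) < v(c)$.

Let $L^+$ be the integral closure of $K^+$ in $L$. It is the preimage in $\OO_L$ of the integral closure of $K^+/\m_K$ in the residue field. Since $\theta$ and the inclusion agree on residue fields, $L^+$ is also the integral closure of $\theta(K^+)$.

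The extension $\theta: K \to L$ spreads out to a finite \'etale cover $g: U' \to U$ of an affinoid neighbourhood of $z$ \cite[Lem.7.5]{Sch12}. As $U$ shrinks, the completed colimit of the $\OO^+(U')$ is $L^+$. Choose $b \in \m_L$ with $v(\Tr b) < v(c)$ and approximate it by a section of $\OO^+(U')$. Then $c/\Tr(b) \in \m_K$ at $z$. So after shrinking $U$ and rescaling $b$ we have
\begin{equation} \label{equa:trace}
b \in \OO^+(U'), \qquad \Tr_{U'/U}(b) = c.
\end{equation}

\emph{The map $U' \to X$ factors through $Y_q \times \BB^{e+d}$.} The point $z$, the \emph{inclusion} $K \subseteq L$, the chosen $q$-th roots and $\zeta$ together define a map $\OO^+(Y_q \times \BB^e) \to L^+$. By (R3), after shrinking $U$ it is induced modulo $\pi^N$ by a morphism $U' \to Y_q \times \BB^e$. Let $f$ be the composite
\[ U' \to Y_q \times \BB^e \to Y \times \BB^e \xrightarrow{s} X, \]
and let $f'$ be $U' \xrightarrow{g} U \subseteq X$. Modulo $\pi^N$, both induce the map $\OO^+(X) \to K^+ \xrightarrow{\theta} L^+$. Since $\OO^+(X)/\pi^N$ is a finitely generated $\OO_C$-algebra, $f$ and $f'$ are congruent modulo $\pi^N$ once $U$ is small enough. By (R4), $f'$ factors through $Y_q \times \BB^e \times \BB^d$.

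It follows that $c$ kills $H^i(X, \OO^+) \to H^i(U', \OO^+)$ for $i > 0$. By (R2), $\Tr(b \cdot -)$ induces a map $H^i(U', \OO^+) \to H^i(U, \OO^+)$. By \eqref{equa:trace}, its composite with $g^*$ is multiplication by $c$. So $c^2$ kills the restriction to $U$.
\end{proof}

\begin{lemm} \label{lemm:chart}
Let $Y$ be an affinoid which is \'etale over $\BB^d$. Then there is a finite \'etale map $x: Y \to \BB^d$. Let $Y_q$ be its pullback along the map $\BB^d \to \BB^d$ raising the coordinates to the $q$-th power. For every $c \in \m_C$ there is a power $q$ of $p$ such that $c$ kills $H^i(Y_q \times \BB^n, \OO^+)$ for all $i > 0$ and all $n$.
\end{lemm}

\begin{proof}
Let $t: Y \to \BB^d$ be \'etale and let $y: Y \to \BB^d$ be a Noether normalisation. Put $x_j = y_j^{p^m} + \pi t_j$. This map is finite because its reduction is finite \cite[6.3.5]{BGR84}. It is \'etale for large $m$, because $dx = \pi \, dt + p^m y^{p^m-1}dy$.

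Let $g: Y_q \times \BB^n \to \BB^{d+n}$ be the induced finite \'etale map. By (R2) we have to study $H^i := H^i(\BB^{d+n}, g_*\OO^+)$. A function $\kappa \in \OO^+(Y_q \times_{\BB^d} Y_q)$ acts on $g_*\OO^+$ by $f \mapsto \Tr_{\mathrm{pr}_1}(\kappa \cdot \mathrm{pr}_2^* f)$. Call $\kappa$ \emph{decomposable} if it comes from $\OO^+(Y_q) \otimes \OO^+(Y_q)$. The action of such a $\kappa$ factors through a finite free $\OO^+$-module, so by (R1) its action on $H^i$ is killed by $\m_C$.

Let $\iota$ be the idempotent of the diagonal. A multiple $c'\iota$ with $c' \in \OO_C$ acts as multiplication by $c'$. For some $N$ the function $\pi^N\iota$ is decomposable already for $q = 1$. So $\pi^{N+1}$ kills $H^i$ for every $q$.

Let $Y_\infty$ be the pullback of $Y$ to the perfectoid polydisc. By almost purity \cite[Thm.7.9]{Sch12}, $\OO^+(Y_\infty)$ is almost finite \'etale over $\OO_C\langle x^{1/p^\infty} \rangle$. So $c^{1/2}\iota$ comes from $\OO^+(Y_\infty) \otimes \OO^+(Y_\infty)$. Approximate the finitely many functions involved by functions on some $Y_q$. This gives
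\[ c^{1/2}\iota = \kappa_1 + \pi^{N+1}\kappa_2, \]
where $\kappa_1$ is decomposable and $\kappa_2$ is a function on $Y_q \times_{\BB^d} Y_q$. The function $\kappa_2$ is bounded by one at infinite level, so it lies in $\OO^+$. Hence $c^{1/2}$ acts on $H^i$ as $\kappa_1$ does, and $c$ kills $H^i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:fin}]
Let $d = \dim X$; the case $d = 0$ is trivial. Taking a root of $c$, it is enough to find a model for which $c^d$ kills the cokernel. For a formal model $\fX$ write $\rho: X \to \fX$ for the specialisation map, and put $\mathcal{H}^m_\fX = R^m\rho_*\OO^+$. These sheaves vanish for $m > d$.

\emph{For every $\fX$ there is an admissible blowup $f: \fX' \to \fX$ such that $c$ kills $f^{-1}\mathcal{H}^m_\fX \to \mathcal{H}^m_{\fX'}$ for all $m > 0$.} By Tate's acyclicity theorem, $\mathcal{H}^m_\fX$ is a quotient of $R^{m-1}\rho_*(\OO/\OO^+)$. The latter sheaf is quasi-coherent, being a filtered colimit of higher direct images of torsion quasi-coherent sheaves on admissible blowups of $\fX$. So over an affine open $\mathfrak{W} \subseteq \fX$, the $\OO_\fX$-module $\mathcal{H}^m_\fX$ is generated by $H^m(\rho^{-1}\mathfrak{W}, \OO^+)$.

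Cover $\fX$ by finitely many such $\mathfrak{W}$. By Proposition~\ref{prop:local} and quasi-compactness, each $\rho^{-1}\mathfrak{W}$ has a finite cover by affinoids $U$ such that $c$ kills the restriction of all these generators to $U$. Choose $\fX'$ so that every $U$ is the preimage of an open of $\fX'$. The claim follows by looking at stalks.

\emph{The cokernel is killed by $c^d$.} Let $F_m(\fX) \subseteq H^i(X, \OO^+)$ be the image of $H^i(\fX, \tau^{\leq m}R\rho_*\OO^+)$. For $m > 0$, a class in this last group comes from $\tau^{\leq m-1}$ if and only if its image in $H^{i-m}(\fX, \mathcal{H}^m_\fX)$ is zero. So for $\fX'$ as above,
\[ c \cdot F_m(\fX) \subseteq F_{m-1}(\fX'). \]
We have $F_d(\fX) = H^i(X, \OO^+)$. After $d$ successive blowups we therefore reach a model $\fX$ with $c^d H^i(X, \OO^+) \subseteq F_0(\fX)$ for all $i$. Since $C$ is algebraically closed and $X$ is reduced, $\rho_*\OO^+$ is finite over $\OO_\fX$ by the theorem of Grauert and Remmert \cite[6.4.3]{BGR84}. So after replacing $\fX$ by a finite modification, $F_0(\fX)$ is the image of $H^i(\fX, \OO_\fX)$.

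Finally, if $X$ is proper then $\fX$ is proper over $\OO_C$ \cite{Tem00}, and so $H^i(\fX, \OO_\fX)$ is a finitely generated $\OO_C$-module \cite[Ch.I, \S11]{FK18}.
\end{proof}

\end{document}
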